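\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Unique continuation from a rough boundary]{Unique continuation for Einstein metrics from a rough boundary at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unique continuation for asymptotically hyperbolic Einstein metrics whose conformal infinity is only continuous, at the optimal order $o(x^n)$. We also prove unique continuation, and find the optimal order, in the complex, quaternionic and octonionic cases.
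\end{abstract}
\maketitle

Two asymptotically hyperbolic Einstein metrics that agree to high enough order at infinity are isometric near infinity. We show that this requires no differentiability of the conformal infinity, and we determine the exact order for each of the four hyperbolic geometries.

Let $X$ be a ball in $\R^n$, $n\ge3$, and let $M=(0,x_0)\times X$, with coordinates $(x,y)$. Metrics are smooth on the open manifold $M$. Estimates are understood as $x\to0$, uniformly over compact subsets of $X$. A metric $g$ has conformal infinity $[\gamma]$ if
\begin{equation}\label{ah}
\Big|g-\frac{dx^2+\gamma}{x^2}\Big|_g\longrightarrow0 .
\end{equation}
For smooth $\gamma$, the expansion of an Einstein metric \cite{FG,CDLS} has one undetermined term, of order $x^n$. Biquard \cite{Biq08} and Anderson--Herzlich \cite{AH} proved that $\gamma$ and this term determine the metric near any boundary point. The second paper also has a version in finite regularity, within the class of $C^2$ compactifications. Biquard left two questions open. Does agreement to order $o(x^n)$ suffice when $\gamma$ is only $C^{2,\alpha}$, or even $C^\alpha$? And what happens for the other geometries of \cite{Biq00}? The answer to the first is that continuity is enough.

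\begin{thm}\label{th:1}
Let $g_1,g_2$ be metrics on $M$ with $\Ric(g_i)=-ng_i$. Suppose that $g_1$ satisfies \eqref{ah} for a continuous metric $\gamma$, and that
\[|g_2-g_1|_{g_1}=o(x^n).\]
Then, near each point of $\{0\}\times X$, there is a smooth embedding $\Phi$ into $M$ such that $\Phi^*g_2=g_1$ and $d_{g_1}(\Phi(z),z)=o(x^n)$.
\end{thm}

No derivative of either metric appears in the asymptotic hypotheses.

For the second question, view the hyperbolic space $\K H^m$, of real dimension $n+1$ and with $m\ge2$, as a solvable group $S=N\rtimes\R$. The Lie algebra of $N$ is $\mathfrak v\oplus\mathfrak z$, with $\dim\mathfrak v=p$ and $\dim\mathfrak z=q\in\{0,1,3,7\}$. There is a left invariant orthonormal frame $E_0,\dots,E_n$ with $[E_0,E_i]=-\mu_iE_i$, where $\mu_i=1$ on $\mathfrak v$ and $\mu_i=2$ on $\mathfrak z$. The components of the bracket $\Lambda^2\mathfrak v\to\mathfrak z$ are $2\langle I_k\cdot,\cdot\rangle$, for anticommuting orthogonal complex structures $I_1,\dots,I_q$. Put $\cH=p+2q$ and $\Lambda=p+4q$. Then $\Ric=-\Lambda g$, and all our Einstein metrics have this constant. Define
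\[
\delta_*=n\quad\text{if }\K=\R,\qquad \delta_*=\tfrac12\big(\cH+\sqrt{\cH^2+8\Lambda}\,\big)\quad\text{otherwise}.
\]
For $\mathbb CH^m$, $\mathbb HH^m$ and $\mathbb OH^2$, this gives respectively
\[2m+2,\qquad 2m+1+\sqrt{4m^2+12m+17},\qquad 11+\sqrt{193}.\]

Set $r=-\ln x$. A \emph{rate} is a positive nonincreasing function $\ve(r)\to0$ with $\ve(r+1)/\ve(r)$ bounded away from $0$. We call $g$ \emph{asymptotically $\K$-hyperbolic with rate $\ve$} if $M$ has a smooth frame $e_0=\pa_r,e_1,\dots,e_n$, with $e_1,\dots,e_n$ tangent to the slices $\{r\}\times X$, such that:
\begin{itemize}
\item the differences between the structure functions of $(e_a)$ and the structure constants of $(E_a)$ are $O(\ve)$, as are all their derivatives along the frame;
\item the metric $g_0$ making $(e_a)$ orthonormal has injectivity radius bounded below as $r\to\infty$, and $|g-g_0|_{g_0}=O(\ve)$.
\end{itemize}
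The asymptotically symmetric metrics of \cite{Biq00} are locally of this kind, with $\ve=x^\alpha$: take $e_i=x^{\mu_i}Y_i$ for an adapted frame $(Y_i)$ of the boundary. The definition also covers \eqref{ah} with $\gamma$ continuous, and continuous compatible CR structures on a smooth contact manifold. In these two cases one mollifies the adapted frame at scale $x$, within the symplectic frames in the second case. H\"older data then give a frame with rate $x^\alpha$.

\begin{thm}\label{th:2}
Let $g_1,g_2$ be Einstein metrics on $M$, with $g_1$ asymptotically $\K$-hyperbolic with rate $\ve$. Suppose that either
\begin{enumerate}
\item[(i)] $|g_2-g_1|_{g_1}=O(x^\delta)$ for some $\delta>\delta_*$, or
\item[(ii)] $|g_2-g_1|_{g_1}=o(x^{\delta_*})$, and $\ve=x^\alpha$ for some $\alpha>0$.
\end{enumerate}
Then, near each boundary point, $\Phi^*g_2=g_1$ for a smooth embedding $\Phi$ whose displacement satisfies the same bound as $g_2-g_1$.
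\end{thm}

In both theorems the germ of $\Phi$ is unique, so the local isometries patch together along a compact boundary. For smooth CR structures, the complex case is due to Biquard and Herzlich \cite{BH}, with the same exponent. We know of no earlier result in the quaternionic or octonionic case.

The linearized statement holds too, and the exponent cannot be improved.

\begin{thm}\label{th:3}
Let $g_1$ be as in Theorem \ref{th:1} or \ref{th:2}, and let $\dot g$ be an infinitesimal Einstein deformation of $g_1$ satisfying the bound imposed there on $g_2-g_1$. Then $\dot g=\mathcal L_Zg_1$ near each boundary point, for a vector field $Z$ satisfying the same bound.
\end{thm}

\begin{thm}\label{th:4}
For each $\K H^m$ there is an Einstein metric on a region $\{r>r_0\}$ of $S$ that differs from the symmetric metric by $O(x^{\delta_*})$ and is not locally isometric to it.
\end{thm}

The proofs in \cite{Biq08,BH} obtain agreement to infinite order from polyhomogeneous expansions, and then use a smooth geodesic gauge. Neither is available here. We compare the two curvature tensors in a gauge that is only $C^1$, using the Bianchi identities as a first order elliptic system. Infinite order vanishing comes from a blow-up argument, and a Carleman estimate for $d+d^*$ concludes. Theorem \ref{th:1} needs one more step: the Einstein equation forces a Carleson measure estimate on the derivatives of the compactified metric, and this replaces H\"older continuity.

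The idea of coupling an equation for the curvature to transport equations for a frame is taken from Alexakis \cite{Ale} and Wong--Yu \cite{WY}. Convexity enters the Carleman estimate as in Mazzeo \cite{Maz} and Vasy--Wunsch \cite{VW}. The use of Carleson measures follows the theory of scalar equations with rough coefficients \cite{KP}.

\section{The equations}\label{sec:eq}

We work near a fixed boundary point, and shrink $X$ and $x_0$ without notice. We write $O_\infty(w)$ for a bound $O(w)$ that holds for all derivatives along the frame.

Since $[\pa_r,e_i]=-\mu_ie_i+\sum_{j\ge1}O_\infty(\ve)e_j$, Gronwall's lemma compares the $e_i$ on two slices, as vector fields on $X$. Let $\mu=\max\mu_i$ and $\mu'>\mu$. For $t\ge r\gg0$,
\begin{equation}\label{frame}
e_i(t)=\sum_j O(e^{-(t-r)/2})e_j(r),\qquad e_i(r)=\sum_j O(e^{\mu'(t-r)})e_j(t).
\end{equation}
The same argument, applied to iterated derivatives, gives $d\chi=O_\infty(e^{-r/2})$ for every smooth function $\chi$ on $X$.

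We first recover bounds on derivatives.

\begin{lem}\label{lem:reg}
Let $w$ be a rate. Suppose that $g-g_0=O_\infty(\ve)$ and $\Ric(g)+\Lambda g=O_\infty(w)$. If $g'$ is Einstein and $g'-g=O(w)$, there is a smooth embedding $\Psi$, with displacement $O(w)$, such that $\Psi^*g'-g=O_\infty(w)$.
\end{lem}

\begin{proof}
We use a theorem of Anderson \cite[\S3]{And}: if $\Ric$ is bounded on a relatively compact ball, and all balls inside it have almost Euclidean volume, then the harmonic radius at the centre has a uniform lower bound. This applies to $g'$, which is $C^0$ close to $g$. By elliptic regularity, $g'$ has bounded geometry to all orders.

On a ball of small fixed radius, let $\mathbf y$ be harmonic coordinates for $g$, and let $\mathbf y'$ be the $g'$-harmonic functions with the same boundary values. The $g'$-Laplacian of $\mathbf y'-\mathbf y$ is the divergence of a field of size $O(w)$. Hence $\mathbf y'-\mathbf y=O(w)$ in $H^1$, and in $L^\infty$ by \cite[Theorem 8.16]{GT}. The matrices $g'(d\mathbf y',d\mathbf y')$ and $g(d\mathbf y,d\mathbf y)$ therefore differ by $O(w)$ in $L^2$. On a smaller ball they are uniformly Lipschitz, hence uniformly close. So $\mathbf y'$ is a harmonic chart for $g'$ on a ball of fixed size.

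The coefficients of $g$ and $g'$ in their respective charts have bounded derivatives and differ by $O(w)$ in $L^2$. Subtracting the Ricci equations gives a linear elliptic system for this difference, with right side $O_\infty(w)$. Thus $\psi=\mathbf y'^{-1}\circ\mathbf y$ has the required properties on a ball of fixed size.

For two such maps, $F=\psi_1^{-1}\psi_2$ has displacement $O(w)$ and is an isometry between two metrics of the form $g+O_\infty(w)$. The transformation law of the Christoffel symbols gives $|\pa^2F|\le C(w+|\pa F-1|)$. By interpolation and differentiation, $F-\mathrm{id}=O_\infty(w)$. Now take for $\Psi$ the centre of mass \cite{Kar} of the local maps, for $g'$ and a uniform partition of unity. The centre of mass depends smoothly on the points and weights, and equals the common point when the points coincide. So $\psi^{-1}\Psi-\mathrm{id}=O_\infty(w)$ for each $\psi$. Finally, $\Psi$ is injective because it is injective on balls of fixed size and has small displacement.
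\end{proof}

In the setting of Theorem \ref{th:2}, put $\delta=\delta_*$ in case (ii). We have $g_2-g_1=O(w)$ for a rate $w$ such that $e^{\delta r}w$ is nonincreasing, and tends to $0$ in case (ii). We may assume $w\le\ve$. Apply the lemma to $(g_0,g_1)$ and pull back both $g_1$ and $g_2$. Then apply it to $(g_1,g_2)$. We obtain
\begin{equation}\label{reg}
g_1-g_0=O_\infty(\ve),\qquad g_2-g_1=O_\infty(w).
\end{equation}

The orthonormal frame bundle $F_2$ of $g_2$ carries the parallelism $\omega_2$ made of the solder form and the connection form. It takes values in the Euclidean Lie algebra $\mathfrak e=\R^{n+1}\rtimes\mathfrak{so}(n+1)$. The curvature is a function $R_2$ on $F_2$, and
\begin{equation}\label{str}
d\omega_2(Y,Z)+[\omega_2Y,\omega_2Z]=R_2(\omega_2Y,\omega_2Z),
\end{equation}
where $R_2$ is evaluated on the components in $\R^{n+1}$. Orthonormalize $(e_b)$ for $g_1$ to get a frame $(\tilde e_b)$. Let $\omega_1,R_1$ be the corresponding objects for $g_1$, pulled back to $M$ by this frame. A \emph{gauge} is a $C^1$ map $\sigma:M\to F_2$. To a gauge we attach
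\[a=\sigma^*\omega_2-\omega_1,\qquad u=R_2\circ\sigma-R_1,\qquad U=(a,u).\]
The tensor $u$ has zero Ricci contraction. If $a=0$, the projection of $\sigma$ to $M$ is a local isometry from $g_1$ to $g_2$.

Orthonormalizing $(\tilde e_b)$ for $g_2$ gives a gauge $\sigma_0$ with $(a_0,u_0)=O_\infty(w)$.

\begin{lem}\label{lem:gauge}
There is a unique gauge at distance $O(w)$ from $\sigma_0$ such that $a(\pa_r)=0$. It satisfies $U=O(w)$.
\end{lem}

\begin{proof}
Write $\sigma(z)$ as the image of $\sigma_0(z)$ under the time one flow of $\omega_2^{-1}(\xi(z))$, where $\xi:M\to\mathfrak e$. By \eqref{str}, the condition $a(\pa_r)=0$ reads
\[\pa_r\xi=J\xi-a_0(\pa_r)+\mathcal N(z,\xi),\qquad J\xi=[\xi,E_0]+R^S(E_0,\xi).\]
Here $R^S$ is the curvature of $S$. The function $\mathcal N$ has bounded derivatives and vanishes at $\xi=0$, while $\pa_\xi\mathcal N$ and $e_i\pa_\xi\mathcal N$ are $O(\ve+|\xi|)$.

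If $\xi=(Y,\Xi)$ solves $\xi'=J\xi$, then $Y'=\Xi E_0$ and $\Xi'=R^S(E_0,Y)$. So $Y_0'=0$ and $Y_i''=\mu_i^2Y_i$, whence $|e^{tJ}|\le Ce^{\mu|t|}$. In all cases $\delta\ge\delta_*>2\mu$. By \eqref{frame}, the operator
\[f\longmapsto-\int_r^\infty e^{(r-t)J}f(t,y)\,dt\]
is therefore bounded for the norm $\sup w^{-1}(|f|+\sum_i|e_if|)$. For small $x_0$, the contraction principle gives a solution $\xi$ that is $O(w)$ together with its first derivatives. The same argument with the norm $\sup|f|/w$ gives uniqueness.
\end{proof}

We use this gauge from now on, and identify $a$ with its components $a_i=a(e_i)$, $i\ge1$. Subtracting the structure equations gives, for $Y,Z$ among the $e_b$ and in the sense of distributions,
\begin{multline}\label{eqa}
da(Y,Z)+[\omega_1Y,aZ]+[aY,\omega_1Z]\\
-R_1(\omega_1Y,aZ)-R_1(aY,\omega_1Z)-u(\omega_1Y,\omega_1Z)=O(|U|^2).
\end{multline}
Regard a curvature tensor as a $2$-form with values in $\mathfrak{so}(n+1)$. Let $c_b$ be the Clifford multiplication on forms by the $b$-th basis vector, that is, exterior minus interior product. For an Einstein metric, the Bianchi identities say that $\sum c_b\nabla_bR=0$. Since $S$ is symmetric, $\nabla R_2=O(\ve)$. Subtracting, we get
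\begin{equation}\label{equ}
\sum_bc_b\big(\tilde e_bu+\omega_1(\tilde e_b)\cdot u+a(\tilde e_b)\cdot R_1\big)=O(\ve|U|),
\end{equation}
where $\mathfrak e$ acts on tensors through $\mathfrak{so}(n+1)$.

On the model $S$, the left sides of \eqref{eqa} and \eqref{equ} define an overdetermined linear operator $\cP=\sum P^bE_b+P$. The matrices $P^b,P$ are constant, and $P^0$ is injective. On $M$ we have
\begin{equation}\label{sys}
\sum P^be_bU+PU=\sum e_b\mathcal E^b+\mathcal E,\qquad|\mathcal E^b|+|\mathcal E|\le C\ve|U|.
\end{equation}
Let $D=d+d^*$ for the metric $g_1$, acting on forms with values in the fixed space $\mathfrak{so}(n+1)$. Then \eqref{equ}, and \eqref{eqa} on the pair $(e_0,e_i)$, also give
\begin{equation}\label{ineq}
|Du|\le C|U|,\qquad|\pa_ra_i-(J-\mu_i)a_i|\le C(|u|+\ve|a|).
\end{equation}

\section{Estimate for the radial system}\label{sec:rad}

The exponent $\delta_*$ comes from the solutions of $\cP U=0$ that depend only on $r$. In the complex case, the computation below recovers the exponents found in the formal expansion of \cite{Mat}.

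\begin{lem}\label{lem:ode}
Let $\lambda>\delta_*$. If $f(t)=o(e^{-\delta_*t})$ and $|P^0f'+Pf|\le e^{-\lambda t}$ for $t\ge0$, then $|f(t)|\le C_\lambda e^{-\lambda t}$ for $t\ge0$, with $C_\lambda$ independent of $f$.
\end{lem}

\begin{proof}
We first show that a solution $U(r)=o(e^{-\delta_*r})$ of $P^0U'+PU=0$ vanishes. The equations say that $a$ is a variation of the coframe together with the induced variation of the connection, and that $u$ is the variation of the curvature. The corresponding variation $h$ of the metric is thus an $N$-invariant infinitesimal Einstein deformation. By \eqref{eqa}, the $E_0$-component of $a_i$ is killed by $\pa_r+\mu_i$, so it is zero. Hence $h(\pa_r,\cdot)=0$.

For a metric $dr^2+g_r$, put $K=\frac12g_r^{-1}g_r'$ and $H=\Tr K$. The Einstein equation implies
\begin{equation}\label{ode}
K'+HK=\Ric(g_r)+\Lambda,\qquad H'+\Tr K^2=\Lambda .
\end{equation}
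We linearize these equations. The automorphism $(-1,1)$ of $\mathfrak v\oplus\mathfrak z$ shows that the mixed block of $h$ decouples from the diagonal blocks.

The mixed block comes from pulling back $g_r$ by automorphisms $1+\tau(r)$, with $\tau:\mathfrak v\to\mathfrak z$. Up to conjugation by $1+\tau$, the Ricci tensor of the slice is unchanged and $K$ changes by $\frac12(\tau'+\tau'^*)$. Since $[K,\tau']=\tau'$, we find $\tau''+(\cH+2)\tau'=0$. The norm of this block is proportional to $e^r|\tau|$, so it cannot decay faster than $e^{-(\cH+1)r}$. As $\cH+1<\delta_*$ when $q>0$, it vanishes.

For the diagonal blocks write $g_r=e^{2r+2A}\oplus e^{4r+2B}$, with $A,B$ symmetric. In an orthonormal basis the bracket has matrices $J_k=2(I_k+\dot I_k)$, where to first order $\dot I_k=\sum_lB_{kl}I_l-AI_k-I_kA$. The Ricci tensor of the slice is $\frac12\sum J_k^2$ on $\mathfrak v$ and $(-\frac14\Tr J_kJ_l)$ on $\mathfrak z$, see \cite{Eb}. With $\dot H=\Tr A'+\Tr B'$, we obtain
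\begin{align*}
A''+\cH A'+\dot H&=4\sum_k(A-I_kAI_k)-4\Tr B,\\
B''+\cH B'+2\dot H&=2pB-4\Tr A .
\end{align*}
Each map $A\mapsto-I_kAI_k$ is an orthogonal involution. So the trace free parts split into scalar equations $f''+\cH f'=\kappa f$, with $0\le\kappa\le8q$ for $A$ and $\kappa=2p$ for $B$. Let $\alpha,\beta$ be the mean eigenvalues of $A,B$. When $q>0$, the function $\beta-2\alpha$ satisfies the same equation with $\kappa=2p+8q=2\Lambda$. The largest value of $\kappa$ is thus $0$ if $q=0$, and $2\Lambda$ otherwise. In both cases it equals $\delta_*(\delta_*-\cH)$, so all these quantities vanish.

There remains $A=\alpha$, $B=2\alpha$. The two equations \eqref{ode} give $\alpha''+2\cH\alpha'=0$ and $\cH\alpha''+2\Lambda\alpha'=0$. Since $\cH^2>\Lambda$, we get $\alpha'=0$, and so $h=0$. Thus $a$ comes from an infinitesimal rotation of the frame. This rotation is constant because $a(\pa_r)=0$, and it decays, so $U=0$.

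Now let $f$ be as in the statement. Since $P^0$ is injective, the inequality takes the form $f'=\cA f+O(e^{-\lambda t})$, $\mathcal Cf=O(e^{-\lambda t})$, for two constant matrices $\cA,\mathcal C$. Let $W$ be the $\cA$-invariant space of vectors $v$ with $\mathcal Ce^{s\cA}v=0$ for all $s$. The expression $\int_0^1|\mathcal Ce^{s\cA}v|\,ds$ is a norm on the quotient by $W$. Taking $v=f(t)$ shows that $f=f_0+O(e^{-\lambda t})$, where $f_0$ is the projection of $f$ to $W$. Hence $f_0'=\cA f_0+O(e^{-\lambda t})$.

By the first part, no nonzero solution of $v'=\cA v$ in $W$ is $o(e^{-\delta_*t})$. In particular, the eigenvalues of $\cA$ on $W$ have real part at least $-\delta_*$. It follows that $f_0=\int_t^\infty e^{(t-s)\cA}O(e^{-\lambda s})\,ds=O(e^{-\lambda t})$.
\end{proof}

\section{Carleman estimate and proof of Theorem \ref{th:2}}\label{sec:carl}

Choose $\chi\in C_c^\infty(X)$ with $0\le\chi\le1$, equal to $1$ near the given boundary point. Put
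\[\phi=r+2\ln\chi .\]
On $\{\phi\ge0\}$, all derivatives of $\phi-r$ are $O(e^{-r/2}/\chi)=O(e^{-\phi/2})$. So the high level sets of $\phi$ are strictly convex, like those of $r$, and they stay over the support of $\chi$.

\begin{lem}\label{lem:carl}
Let $T$ be large enough, depending only on $g_1$ and $\chi$. Suppose that $U=(a,u)$ satisfies \eqref{ineq}, and that $U=O(e^{-\lambda r})$ for every $\lambda$. Then $U=0$ on $\{\phi>T+1\}$.
\end{lem}

\begin{proof}
We first prove that, for $\lambda\gg0$ and $u$ compactly supported in $\{\phi>T\}$,
\begin{equation}\label{carl}
\lambda\int e^{2\lambda\phi}|u|^2\le C\int e^{2\lambda\phi}|Du|^2 .
\end{equation}
Let $\ell=|d\phi|$ and $\nu=\nabla\phi/\ell$, and let $K$ be the second fundamental form of the level sets. Given $\epsilon>0$, for large $T$ we have
\[|\ell-1|+|\nu\ell|+|\nabla_\nu\nu|\le\epsilon,\qquad\tfrac12\le K\le3,\]
and the derivatives of $\ell$ and $\nu$ are bounded independently of $\epsilon$. For an orthonormal basis $(Y_i)$ of $\nu^\perp$, set
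\[\gamma_i=-c(\nu)c(Y_i),\qquad B=\sum\gamma_i\nabla_{Y_i},\qquad B_K=\sum\gamma_i\nabla_{KY_i}.\]
With $v=e^{\lambda\phi}u$, we have $-c(\nu)e^{\lambda\phi}Du=\nabla_\nu v+(B-\lambda\ell)v$. Let $\cA$ be the skew part of $\nabla_\nu$, and $\cS$ the symmetric part of $B-\lambda\ell$. They differ from these operators by bounded terms of order zero, independent of $\lambda$. Put $E=\|\cA v\|+\|\cS v\|$. Then
\begin{gather*}
\|(\cA+\cS)v\|^2\ge\tfrac12E^2+\langle[\cS,\cA]v,v\rangle,\\
|[\cS,\cA]v-B_Kv|\le C\epsilon(|\nabla v|+\lambda|v|)+C|v|.
\end{gather*}

For $i\ne j$ the matrix $\gamma_i\gamma_j$ is skew. For a skew matrix $\Omega$, integration by parts reduces $\langle\nabla_{Y_k}v,\Omega\nabla_{Y_l}v\rangle$ to terms of lower order. Writing $\nabla^\top$ for the derivative along the level sets, we deduce
\begin{gather*}
\|Bv\|^2=\|\nabla^\top v\|^2+O(\|v\|\|\nabla^\top v\|+\|v\|^2),\\
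\langle\ell^{-1}B_Kv,Bv\rangle\ge\tfrac13\|\nabla^\top v\|^2-C\|v\|^2 .
\end{gather*}
Now $Bv=\lambda\ell v+\cS v+O(|v|)$. The first line therefore gives
\[\tfrac12\lambda\|v\|-CE\le\|\nabla^\top v\|\le\|\nabla v\|\le C(\lambda\|v\|+E),\]
and the second then gives $\lambda\langle B_Kv,v\rangle\ge C^{-1}\lambda^2\|v\|^2-CE^2$. For small $\epsilon$ and large $\lambda$ we conclude that $\|(\cA+\cS)v\|^2\ge C^{-1}\lambda\|v\|^2$. This proves \eqref{carl}.

The rest follows \cite{Biq08}. Integration by parts in $r$ gives
\[\lambda^2\int_{\phi>T}e^{2\lambda\phi}|a|^2\le C\int_{\phi>T}e^{2\lambda\phi}|\pa_ra|^2,\]
since the boundary term has the right sign. By \eqref{ineq}, the weighted norm of $a$ is bounded by that of $u$ for large $\lambda$. Apply \eqref{carl} to $u$, cut off between $\phi=T$ and $\phi=T+1$. The decay of $U$ allows us to remove a further cutoff at large $r$. We get
\[(\lambda-C)\int_{\phi>T+1}e^{2\lambda\phi}|u|^2\le Ce^{2\lambda(T+1)}\int_{T<\phi<T+1}|u|^2 .\]
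Letting $\lambda\to\infty$ shows that $u=0$ on $\{\phi>T+1\}$. The estimate for $a$, applied on this set, gives $a=0$.
\end{proof}

The lemma applies in particular on the model. Identify $S$ with $\R\times N$ by $(\rho,y)\mapsto y\exp(\rho E_0)$. Then $E_0=\pa_\rho$ and $E_i=e^{-\mu_i\rho}Y_i$, with $Y_i$ left invariant on $N$, and the measure $d\rho\,dy$ is right invariant. For a function $U$ on $S$ and $\varphi\in C_c^\infty(S)$, put
\[f_\varphi(t)=\int U(\rho+t,y)\varphi(\rho,y)\,d\rho\,dy.\]

\begin{lem}\label{lem:liou}
Let $U$ be a locally bounded solution of $\cP U=0$ on $S$, with $|U|\le Ce^{-\delta_*\rho}$ for $\rho\ge0$. If $f_\varphi(t)=o(e^{-\delta_*t})$ for every $\varphi$, then $U=0$.
\end{lem}

\begin{proof}
We have $P^0f_\varphi'+Pf_\varphi=\sum_ie^{-\mu_it}P^if_{E_i\varphi}$. By Lemma \ref{lem:ode} and induction, $f_\varphi=O(e^{-(\delta_*+k)t})$ for every $k$, uniformly on bounded sets of test functions. For $\psi\in C_c^\infty(S)$, the convolution $U^\psi(z)=\int\psi(z')U(z'z)\,dz'$ is a smooth solution of $\cP U^\psi=0$. Its value at $(t,y)$ is $f_\varphi(t)$ with $\varphi=\psi(\cdot\,y^{-1})$, so it decays faster than every exponential, locally uniformly in $y$. By Lemma \ref{lem:carl}, $U^\psi$ vanishes at some point $z$ independent of $\psi$. Since $\psi$ is arbitrary, $U=0$.
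\end{proof}

We now prove Theorem \ref{th:2}. Fix $\beta>0$, take $T$ large, and set
\[W_L=e^{\delta r+\beta\min(\phi,L)},\qquad\Sigma_L=\sup_{\phi\ge T}W_L|u|<\infty .\]
For $t\ge0$ we have $|e^{-t(J-\mu_i)}|\le Ce^{2\mu t}$, and $\delta>2\mu$. Integrate the second inequality of \eqref{ineq} from infinity and absorb the term $\ve|a|$. This gives $W_L|U|\le C\Sigma_L$ on $\{\phi\ge T\}$, with $C$ independent of $L$.

We claim that $\Sigma_L$ is bounded. If not, there are $L_j$ and points $z_j$ with $W_{L_j}|u|(z_j)\ge\frac12\Sigma_{L_j}\to\infty$. Since $e^{\delta r}u$ is bounded, $\phi(z_j)\to\infty$. Define $\Theta_j(\rho,\exp\sum y^iE_i)\in M$ by starting at $z_j$, following $\sum y^ie_i$ for time $1$, and then $\pa_r$ for time $\rho$. Along these paths, the pullback of the coframe solves linear differential equations whose coefficients are the structure functions. So on each compact subset of $S$, the map $\Theta_j$ is eventually a local diffeomorphism, and $\Theta_j^*e_b\to E_b$ smoothly. Also $\phi\circ\Theta_j-\phi(z_j)\to\rho$.

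The functions $U_j=U\circ\Theta_j/|u(z_j)|$ are thus locally uniformly bounded. For each compact $N_0\subset N$ and large $j$, they satisfy
\begin{equation}\label{Uj}
|U_j|\le Ce^{-\delta\rho}\quad\text{on }[0,\infty)\times N_0,
\end{equation}
with $C$ independent of $j$ and $N_0$. By \eqref{ineq} and the ellipticity of $D$, the components $u_j$ are bounded in $W^{1,s}_{\rm loc}$ for every finite $s$. Along a subsequence, $a_j$ converges weakly and $u_j$ locally uniformly. The limit $U_\infty$ is not zero, because $|u_j|=1$ at the origin. By \eqref{sys}, $\cP U_\infty=0$. In case (i), this contradicts Lemma \ref{lem:liou}.

In case (ii) we must check the hypothesis on $f_\varphi$. For the measure $dm_j=e^{-\cH\rho}\Theta_j^*\vol^{g_0}$, each $e_b$ has divergence $O(\ve)$. As $\ve$ is integrable, $dm_j$ is comparable to $d\rho\,dy$ on $[0,\infty)\times N_0$, uniformly in $j$. Put $\varphi_t(\rho,y)=\varphi(\rho-t,y)$ and $f_j(t)=\int U_j\varphi_t\,dm_j$. By \eqref{frame}, $e_i\varphi_t=O(e^{-t/2})$ for $i\ge1$. Testing \eqref{sys} against $\varphi_t$ and using \eqref{Uj}, we get
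\[|P^0f_j'+Pf_j|\le Ce^{-\lambda t},\qquad\lambda=\delta_*+\min(\alpha,\tfrac12),\]
with $C$ independent of $j$. For each $j$ we have $f_j=o(e^{-\delta_*t})$. Lemma \ref{lem:ode} gives $|f_j|\le Ce^{-\lambda t}$ uniformly in $j$. This bound passes to the limit, and again contradicts Lemma \ref{lem:liou}.

The claim holds for all $\beta$ and $\chi$, so $U$ decays faster than every exponential. By Lemma \ref{lem:carl}, $a=0$ near the boundary point. The projection of $\sigma$ is then a local isometry, hence smooth. It is $O(w)$-close to the identity in $C^1$, so it is an embedding. Undoing the maps of Lemma \ref{lem:reg} gives $\Phi$.

Two such maps $\Phi$ differ by an isometry $F$ of $g_1$ with displacement $O(w)$, after enlarging $w$ if necessary. As in Lemma \ref{lem:reg}, $F-\mathrm{id}=O_\infty(w)$. The uniqueness in Lemma \ref{lem:gauge}, for the pair $(g_1,g_1)$, then gives $F=\mathrm{id}$.

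\section{Continuous conformal infinity: proof of Theorems \ref{th:1} and \ref{th:3}}\label{sec:cont}

Under the hypotheses of Theorem \ref{th:1}, we may assume \eqref{reg} with $w=o(x^n)$. Write $g=g_1$ and $\Delta=\dv\nabla$. We shall find a diffeomorphism with displacement $o(x^n)$ after which $g_2-g=O(x^{n+1/2})$. Theorem \ref{th:2}(i) then applies.

\subsection*{Harmonic coordinates}
We have $\Delta x^s=(s(s-n)+o(1))x^s$. Also $\Delta y^i=o(x)$, so $|\Delta y^i|\le\epsilon x+C_\epsilon x^{3/2}$ for every $\epsilon>0$. Solve Dirichlet problems on an exhaustion of $M$, with $x$ and $x^{3/2}$ as barriers. This gives harmonic functions $\tilde y^i=y^i+o(x)$, and interior estimates give the same bound for all derivatives of the correction along the frame.

Put $G^{ij}=g(d\tilde y^i,d\tilde y^j)$ and $\tilde x=(\det G)^{1/2n}$. The ratio $\tilde x/x$ has a continuous positive extension to the boundary, and its derivatives along the frame tend to $0$. So $(\tilde x,\tilde y)$ is a change of coordinates that is $C^1$ up to the boundary. We drop the tildes and again set $r=-\ln x$.

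Let $\pa$ stand for any of the fields $\pa_r$ and $\pa_i=x\,\pa/\pa y^i$. Write
\[G=x^2\Gamma,\qquad g(dr,dy^i)=xb^i,\qquad|dr|^2=1+2\eta,\qquad\kappa=(\pa\Gamma,b,\eta).\]
Then $\det\Gamma=1$, the matrix $\Gamma$ is continuous up to the boundary, and every $\pa^j\kappa$ tends to $0$. If $\kappa$ vanishes identically, $g$ is hyperbolic. We denote by $\sL$ any linear combination of the $\pa^j\kappa$ whose coefficients are smooth functions of $\Gamma$. We denote by $\sQ$ any sum of products of two of the $\pa^j\kappa$, with coefficients that are smooth functions of $\Gamma$ and of finitely many $\pa^j\kappa$. We claim that
\begin{align}
\pa_r^2\Gamma+n\pa_r\Gamma+\pa_i(\Gamma^{ij}\pa_j\Gamma)&=\sQ,\label{G1}\\
(\pa_r+n)\eta&=F(\Gamma)\pa^2\Gamma+\sQ,\label{G2}\\
(\pa_r+n-1)b^i&=\Gamma^{ij}\pa_j\eta-\pa_j\Gamma^{ij}+\sQ,\label{G3}
\end{align}
where $F(\Gamma)\pa^2\Gamma$ is linear in the second derivatives of $\Gamma$.

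At a given point, make $G=1$ by a linear change of $y$, and let $\nu$ be the outward unit vector in $\ker dy$. Write $\nabla^2y^i(\nu,\nabla y^j)=-\delta_{ij}+s_{ij}$. Then $s$ and the other components of $\nabla^2y^i$ vanish when the jet of $\kappa$ does. Bochner's formula gives $\Delta G=4-4(s+s^T)-2n+\sQ$, while $\sum_a(\nabla_aG)^2=4-4(s+s^T)+\sQ$. Hence
\[\dv(G^{-1}\nabla G)=-2n+\sQ .\]
The trace of this identity is $\Delta r=n+\sQ$. Its trace free part gives $\Delta\Gamma=\sQ$, which is \eqref{G1}. The mean curvature of the slices is therefore $H=\dv(\nabla r/|\nabla r|)=n-n\eta-\pa_r\eta+\sQ$. By the Gauss equation, their scalar curvature is $2(n-1)(H-n)+\sQ$. Their metric is $x^{-2}(\Gamma^{-1}+\sQ)$, and \eqref{G2} follows. Finally, \eqref{G3} is the equation $\Delta y^i=0$, the volume element being $x^{-n}(1-\eta+\sQ)\,dr\,dy$.

\begin{lem}\label{lem:carleson}
Every $\sL$ is a sum of terms of the form $\pa\sL$ and $\sQ$. Moreover, for each $j$, locally uniformly in $y_0$,
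\[\lim_{\ell\to0}\ \ell^{-n}\int_{x<\ell,\ |y-y_0|<\ell}|\pa^j\kappa|^2\,dr\,dy=0 .\]
\end{lem}

\begin{proof}
A function of $\Gamma$ can be moved inside $\pa\sL$ at the cost of a term $\sQ$. So it is enough to prove the first assertion for the components of $\kappa$. For these it follows from \eqref{G1}--\eqref{G3} and the identity $\pa_i\Gamma=\pa_i\pa_r\Gamma-\pa_r\pa_i\Gamma$.

For the second assertion, dilate so that $\ell=1$. This preserves the fields $\pa$ and the equations. On a fixed larger box, let $\epsilon$ bound $\Gamma-\Gamma_0$, where $\Gamma_0=\Gamma(0,y_0)$, together with $\kappa$ and sufficiently many of its derivatives. We can take $\epsilon\to0$ as $\ell\to0$. Let $\zeta=\zeta_1(y)\zeta_2(r)$ be a cutoff equal to $1$ on $\{|y|\le1,\ 0\le r\le R\}$ and supported in $\{|y|\le2,\ -1\le r\le R+1\}$. Since $\pa_i\zeta=O(x)$, the supremum of $|\pa\zeta|$ on unit hyperbolic balls has bounded integral, uniformly in $R$. Put
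\begin{equation}\label{norm}
\|f\|^2=\int\zeta^2|f|^2\,dr\,dy,
\end{equation}
and $N_j=\sum_{i\le j}\|\pa^i\kappa\|$. We may assume that $j$ is large. In the estimates below, the variation of $\zeta$ contributes $O(\epsilon^2)$ to squared norms.

Multiply \eqref{G1} by $\zeta^2(\Gamma-\Gamma_0)$ and integrate. The first order term gives a total derivative, so
\[\|\pa\Gamma\|^2\le C\epsilon^2+C\epsilon N_j^2 .\]
Interpolation on the unit ball $B_z$ gives $|\pa^i\kappa(z)|^2\le C\epsilon\|\kappa\|_{L^2(B_z)}$. Hence $\|\sQ\|\le C\epsilon(N_0+1)$ for each of the finitely many terms $\sQ$ that we use. Interior elliptic estimates for \eqref{G1} now bound the higher derivatives of $\Gamma$ by $C(\|\pa\Gamma\|+\epsilon N_0+\epsilon)$.

For a constant $c>0$ and $f=O(\epsilon)$, we have $c^2\|f\|^2\le\|(\pa_r+c)f\|^2+C\epsilon^2$. Also $\pa_i(\pa_r+c)=(\pa_r+c+1)\pa_i$. So \eqref{G2} gives the same bound for $\eta$ and its derivatives, and then \eqref{G3} gives it for $b$ and its derivatives. Thus $N_j\le C(\|\pa\Gamma\|+\epsilon N_0+\epsilon)$. For small $\epsilon$ we conclude that $N_j\le C\epsilon$, and we let $R\to\infty$.
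\end{proof}

\subsection*{The equation for the difference}
Let $h=g_2-g$. Solve
\[(\nabla^*\nabla+n)Z=\dv h-\tfrac12d\Tr h\]
by exhaustion. Kato's inequality and the barriers $x^n$, $x^{n+1/2}$ give $Z=o(x^n)$, with all derivatives. The tensor $k=h+\mathcal L_Zg$ is then $o(x^n)$, and
\begin{equation}\label{k}
\dv k=\tfrac12d\Tr k,\qquad\nabla^*\nabla k-2\mathring Rk=O_\infty(x^{2n}).
\end{equation}
Since $(\exp Z)^*g_2-g=k+O(x^{2n})$, it remains to prove that $k=O(x^{n+1/2})$.

Put $\hat e_i=(\Gamma^{1/2})^{ij}\pa_j$, and take components in the frame obtained by orthonormalizing $(\pa_r,\hat e_i)$. Let $\tau=\Tr k$. Let $f$, $v_i$, $t_{ij}$ be the normal, mixed and tangential components of the trace free part $k^\circ$. Set
\[\Box_{s,s'}=(\pa_r+s)(\pa_r+s')+\sum\hat e_i^2 .\]
When $\kappa=0$, we have $\nabla_{\hat e_i}\pa_r=\hat e_i$, $\nabla_{\hat e_i}\hat e_j=-\delta_{ij}\pa_r$ and $\mathring Rk^\circ=k^\circ$. Let $\equiv$ denote equality modulo $O(x^{2n})$ and modulo terms $(\sL+\sQ)\pa^l(\tau,f,v,t)$ with $l\le2$. With $c=\frac12-\frac1{n+1}$, the equations \eqref{k} read
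\begin{gather*}
(\pa_r+n+1)f+\hat e_iv_i\equiv c\,\pa_r\tau,\qquad(\pa_r+n+1)v_j+\hat e_it_{ij}\equiv c\,\hat e_j\tau,\\
\Box_{0,n}\tau\equiv2n\tau,\qquad\Box_{0,n}f\equiv4\hat e_iv_i+2nf,\\
\Box_{0,n}v_j\equiv2\hat e_it_{ij}-2\hat e_jf+(n+1)v_j,\\
\Box_{0,n}t_{ij}\equiv-2(\hat e_iv_j+\hat e_jv_i+\delta_{ij}f).
\end{gather*}
Use the first line to eliminate the divergences. With $s_\pm=\frac12(n\pm\sqrt{n^2+8n})$, we get the triangular system
\begin{equation}\label{tri}
\begin{aligned}
\Box_{s_-,s_+}\tau&\equiv0,&\Box_{2,n+2}f&\equiv4c\,\pa_r\tau,\\
\Box_{1,n+1}v_j&\equiv2\hat e_j(c\tau-f),\qquad&\Box_{0,n}t^\circ_{ij}&\equiv-2(\hat e_iv_j+\hat e_jv_i)^\circ .
\end{aligned}
\end{equation}
For the first three operators $\Box_{s,s'}$ we have $s<n<n+\frac12<s'$.

\subsection*{Improved decay}
Put $V=(V_1,V_2,V_3,V_4)=x^{-n}(\tau,f,v,t^\circ)$, so that $V\to0$ at the boundary. Define $\phi$ as in Section \ref{sec:carl}, in the new coordinates. We must show that $\Sigma_L=\sup_{\phi\ge T}e^{\min(\phi,L)/2}|V|$ is bounded.

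If not, choose $L_j$ and almost maximizing points $z_j$ as before. Translate and dilate so that $z_j$ becomes the point $x=1$, $y=0$, and let $V^j$ be the rescaled function $V/|V(z_j)|$. Since $|V(z_j)|\ge\frac12\Sigma_{L_j}x(z_j)^{1/2}$, the remainder $O(x^{2n})$ contributes $o(1)x^n$ to the equations for $V^j$. Here and below, $o(1)$ refers to $j\to\infty$. On each box $\{x<\ell,\ |y|<\ell\}$, the $V^j$ are uniformly bounded, and so are their derivatives, by \eqref{k}. A subsequence converges locally smoothly on the half-space to a limit with
\[|V^\infty|\le2\max(1,x^{1/2}),\qquad|V^\infty(1,0)|=1 .\]
The function $x^nV^\infty$ solves \eqref{tri} exactly, with constant $\Gamma$.

For each of the first three operators, the function $W=x^n+x^{n+1/2}$ satisfies $\Box W\le-C^{-1}W$. A solution of $\Box\varphi=0$ with $\varphi/W$ bounded therefore vanishes, by the maximum principle on hyperbolic space. This gives successively $V^\infty_1=V^\infty_2=V^\infty_3=0$. The last equation becomes
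\[\Big(\pa_x^2+\frac{n+1}x\pa_x+\Gamma^{ij}\pa_{y^i}\pa_{y^j}\Big)V^\infty_4=0 .\]
So $V^\infty_4$ is harmonic on $(\R^{n+2}\setminus0)\times\R^n$, with $x$ as the radius in the first factor. It is bounded near $x=0$, so the singularity is removable. It grows sublinearly, so it is constant. We now show that this constant is zero, which is the desired contradiction.

Take $\zeta=\zeta_1(y)\zeta_2(r)$, where $\zeta_1\neq0$ is a fixed cutoff. The function $\zeta_2$ rises from $0$ to $1$ on $[R_0,R_0+1]$ and returns to $0$ on $[R,R+1]$, with $0\le R_0<R-1$. We use the norm \eqref{norm}, and all bounds are uniform in $R_0$ and $R$. By Lemma \ref{lem:carleson}, $\|\sL\|=o(1)$ and $\int\zeta^2|\sQ|=o(1)$. If $\psi$ is either $1$ or a component of $V^j$, and $l\le2$, then
\begin{equation}\label{err}
\Big|\int\zeta^2(\sL+\sQ)(\pa^lV^j)\,\psi\,dr\,dy\Big|\le o(1)\,(1+\|\pa V^j\|).
\end{equation}
The term $\sQ$ is immediate. For the term $\sL$, use the Cauchy--Schwarz inequality when $l=1$, and integrate by parts once when $l=2$. When $l=0$, first write $\sL$ as a sum of terms $\pa\sL$ and $\sQ$, then integrate by parts.

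Observe that $x^{-n}\Box_{s,s'}x^n=\Box_{s-n,s'-n}$. Multiply the equation for $V^j_i$ by $-\zeta^2V^j_i$ and integrate. The terms containing $\pa\zeta$ are bounded, and the terms containing derivatives of $\Gamma$ are covered by \eqref{err}. For $i\le3$ the coefficient $(n-s)(s'-n)$ is positive. For $i=4$, we move the derivative on the right side from $V^j_3$ to $V^j_4$. We obtain
\begin{align*}
\|\pa V^j_i\|^2+\|V^j_i\|^2&\le C\Big(1+\|\pa V^j\|+\sum_{l<i}\big(\|\pa V^j_l\|^2+\|V^j_l\|^2\big)\Big),\quad i\le3,\\
\|\pa V^j_4\|^2&\le C\big(1+\|\pa V^j\|+\|V^j_3\|^2\big).
\end{align*}
Hence $\|\pa V^j\|\le C$.

Finally, multiply the equation for $V^j_4$ by $\zeta^2$ and integrate by parts. The tangential derivatives of $\zeta$ contribute $O(e^{-R_0})$. By \eqref{err},
\[\Big|\int V^j_4\,(\pa_r^2+n\pa_r)(\zeta^2)\,dr\,dy\Big|\le Ce^{-R_0}+o(1).\]
Let $R\to\infty$ with $j$ fixed. The part of the integral over $[R,R+1]$ tends to $0$, because $V^j$ vanishes at the boundary. This is where the hypothesis $o(x^n)$ is used. Next let $j\to\infty$, to get $n|V_4^\infty|\int\zeta_1^2\le Ce^{-R_0}$. Since $R_0$ is arbitrary, $V_4^\infty=0$. Theorem \ref{th:1} is proved.

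\subsection*{The infinitesimal case}
We may assume $g_1-g_0=O_\infty(\ve)$. The second use of Lemma \ref{lem:reg} is replaced by the following. On each ball of a uniform cover, solve the Dirichlet problem $(\nabla^*\nabla+\Lambda)Z=\dv\dot g-\frac12d\Tr\dot g$. Then $Z=O(w)$ in $W^{1,s}$ for all finite $s$. The tensor $\dot g+\mathcal L_Zg_1$ solves a homogeneous elliptic equation, and so does the difference of two local fields $Z$. Both are therefore $O_\infty(w)$ on smaller balls. Gluing the fields by a partition of unity reduces us to $\dot g=O_\infty(w)$.

Now let $(a,u)$ be the first variation of $(\omega_1,R_1)$. The equation of Lemma \ref{lem:gauge} becomes linear and is solved in the same way. The relations \eqref{sys} and \eqref{ineq} hold as before, and so does \eqref{k} with $h=\dot g$. These are the only equations for the difference used above. The conclusion $a=0$ says that $\dot g$ is a Lie derivative of $g_1$, which proves Theorem \ref{th:3}.

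\section{Proof of Theorem \ref{th:4}}

In the real case, take the Einstein metric of \cite{HM},
\[x^{-2}\big((1-x^n)^{-1}dx^2+(1-x^n)dy_1^2+dy_2^2+\dots+dy_n^2\big).\]
The plane $(y_2,y_3)$ has curvature $-1+x^n$, so this metric is not hyperbolic.

For $q>0$, consider $dr^2+e^{2r+2\alpha}g_{\mathfrak v}+e^{4r+2\beta}g_{\mathfrak z}$, where $\alpha,\beta$ are functions of $r$. Put $s=\beta-2\alpha$, $k_1=1+\alpha'$, $k_2=2+\beta'$ and $H=pk_1+qk_2$. The components $\Ric(\pa_r,E_i)$ vanish, since $\Tr(K\circ\operatorname{ad}E_i)=0$. The first equation of \eqref{ode} is
\[s'=k_2-2k_1,\qquad k_1'=\Lambda-Hk_1-2qe^{2s},\qquad k_2'=\Lambda-Hk_2+pe^{2s}.\]
The second is then equivalent to the vanishing of
\[\mathcal G=H^2-pk_1^2-qk_2^2+pqe^{2s}-(n-1)\Lambda .\]
One computes $\mathcal G'=-2H\mathcal G$. So $\{\mathcal G=0\}$ is an invariant surface, smooth at the fixed point $(s,k_1,k_2)=(0,1,2)$. By the computation of Section \ref{sec:rad}, the eigenvalues at this point are $-\delta_*$, $\delta_*-\cH>0$ and $-2\cH$. The last one belongs to $d\mathcal G$, so the fixed point is a saddle on the surface. Its stable curve gives a nonconstant solution converging at the rate $e^{-\delta_*r}$. Taking $\alpha=-\int_r^\infty(k_1-1)$ and $\beta=-\int_r^\infty(k_2-2)$, we obtain an Einstein metric within $O(x^{\delta_*})$ of the model.

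The operator $R(\cdot,\pa_r)\pa_r$ has eigenvalues $-(k_i'+k_i^2)$ on the slices. If the metric were locally isometric to $\K H^m$, we would have $k_i'+k_i^2=i^2$ for $i=1,2$. A solution of this equation with $k_i-i=o(e^{-2ir})$ is constant. Since $\delta_*>4$, our solution would be constant, a contradiction.

\begin{rem}[The borderline exponent]
Some condition on $\ve$ is needed in Theorem \ref{th:2}(ii). In the examples above, replace the coordinate $r$ by $r-\ln r$. The model then has rate $1/r$, and the difference of the two metrics becomes $o(x^{\delta_*})$. So Theorem \ref{th:1} uses more than the convergence of the geometry to that of the model. We do not know whether its analogue holds for a CR structure that is only continuous. In that case Theorem \ref{th:2} covers every exponent $\delta>2m+2$, but not the bound $o(x^{2m+2})$.
\end{rem}

\end{document}
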